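\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Unknotting Symplectic and Lagrangian Tori in the Four-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $T$ be a symplectic torus in the $4$-torus with a constant symplectic form. Every finite family of lifts of $T$ to $T^2\times\rr^2$ determines a commuting pair of braids. We prove that all of these braids are trivial if and only if the full preimage of $T$ in some finite cover is smoothly isotopic to a union of parallel affine tori. We deduce that every homologically nontrivial Lagrangian torus in the $4$-torus is unknotted in this sense, that its complement has the standard homotopy type, and that Luttinger surgery along it always gives a manifold homeomorphic to a torus bundle.
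\end{abstract}

\maketitle

\section{Introduction}

A neighborhood of a symplectic torus of self-intersection $0$ contains the product of a circle with any closed braid as a symplectic submanifold. Fintushel and Stern \cite{fs:fixed}, and then Etg\"u and Park \cite{ep}, used this to produce infinitely many homologous, non-isotopic symplectic tori. Lagrangian tori can be smoothly knotted as well, by the work of Vidussi \cite{vidussi} and Fintushel and Stern \cite{fs:lagrangian}.

It is much harder to show that an \emph{arbitrary} symplectic or Lagrangian torus is unknotted. The theorems of this kind that we know rely on pseudoholomorphic spheres, in the manifold itself or in a compactification of it. They include the unknottedness theorems in $T^*T^2$ of Eliashberg and Polterovich \cite{elp:unknot}, the theorem of Hind and Ivrii \cite{hi} on sections of ruled surfaces, the classification of Lagrangian tori in $S^2\times S^2$, $\cp^2$ and $T^*T^2$ by Dimitroglou Rizell, Goodman and Ivrii \cite{dgi}, and the recent solution of the symplectic isotopy problem in $\cp^2$ (see \cite{lls} and the work of Gu cited there).

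In this paper we prove an unknotting theorem in a closed manifold that contains no such spheres. Let $T^4=\rr^4/\Lambda$ carry a constant symplectic form $\omega$. We call an embedded torus in $T^4$ \emph{virtually linear} if its full preimage in some finite cover of $T^4$ is smoothly isotopic to a union of parallel affine tori. Our first result says that braids are the only obstruction to this property. The braid monodromy in its statement is described in Definition~\ref{def:monodromy}.

\begin{theorem}\label{theorem:1}
Let $T$ be an embedded symplectic torus in $(T^4,\omega)$, and let $\Gamma\subset\Lambda$ be the image of $\pi_1(T)$. The following are equivalent.
\begin{itemize}
\item[(a)] $T$ is virtually linear.
\item[(b)] Every finite union of lifts of $T$ to $\rr^4/\Gamma$ has trivial braid monodromy.
\item[(c)] The center of $\pi_1(T^4\setminus T)$ contains a subgroup that maps isomorphically onto $\Gamma$.
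\end{itemize}
\end{theorem}

For Lagrangian tori the obstruction always vanishes.

\begin{theorem}\label{theorem:2}
Every embedded Lagrangian torus $L\subset(T^4,\omega)$ with $[L]\neq0$ is virtually linear. Moreover $[L]$ is primitive, and $T^4\setminus L$ is homotopy equivalent to the complement of an affine torus.
\end{theorem}

The closest earlier result that we know is due to Abouzaid and Smith \cite{as}. Using mirror symmetry, they showed that Lagrangian tori of Maslov class zero in the standard $4$-torus cannot be distinguished from linear ones by Floer cohomology, and in particular that their classes are primitive. This does not describe the embedding or its complement. One expects $L$ to be isotopic to an affine torus in $T^4$ itself. We do not prove that: our isotopy is smooth, and it takes place in a finite cover.

Luttinger surgery preserves the symplectic Kodaira dimension \cite{hl}, so a knotted Lagrangian torus in $T^4$ would be a natural source of new symplectic Calabi-Yau $4$-manifolds. For homologically nontrivial tori we can rule out any new homeomorphism type.

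\begin{corollary}\label{cor:luttinger}
Let $X$ be obtained from $(T^4,\omega)$ by a Luttinger surgery along a homologically nontrivial Lagrangian torus. Then $X$ is homeomorphic to a principal $T^2$-bundle over $T^2$, and a finite cover of $X$ is diffeomorphic to such a bundle.
\end{corollary}

It should be noted where the difficulty lies. Finitely many lifts of a torus fit into a ruled surface, where the classical methods apply. But an isotopy found in this way may run through all the other lifts, and a periodic link can be nontrivial even when its finite sublinks are trivial, as a knitted fabric shows. We keep the lifts apart by means of a uniform estimate for pseudoholomorphic cylinders.

In the next section we define the braid monodromy and show that (a) implies (b). In Section~\ref{section:cylinders} we prove the estimate and use cylinders parallel to $T$ to show that (b) implies (c). In Section~\ref{section:isotopy} we use cylinders transverse to $T$ to show that (c) implies (a). Lagrangian tori are treated in Section~\ref{section:lagrangian}.

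\section{Braid Monodromy}\label{section:braid}

We will use positivity of intersections and the standard compactness theory for pseudoholomorphic curves \cite{ms}, together with the following case of a theorem of McDuff \cite{mcduff} (see also \cite{wendl:book}). No genericity is needed in it, since the class of the sphere generates $\pi_2$ and so there is no bubbling.

\begin{theorem}[McDuff]\label{theorem:mcduff}
Give $T^2\times S^2$ a symplectic form for which some sphere $\{{\rm pt}\}\times S^2$ is symplectic, and let $J$ be a tame almost complex structure. Then the $J$-holomorphic spheres in the class of $\{{\rm pt}\}\times S^2$ are embedded and are the fibers of a smooth fibration. A smooth path of tame structures gives a smooth path of fibrations.
\end{theorem}

Let $T\subset T^4$ be an embedded symplectic torus. Since $\int_T\omega>0$, the group $\pi_1(T)$ injects into $\Lambda$, and its image $\Gamma$ spans a symplectic plane $A\subset\rr^4$. Identify the symplectic complement $A^\omega$ with $\cc$. Then
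\[
E\,:=\,\rr^4/\Gamma\,=\,B\times\cc,\qquad B:=A/\Gamma,
\]
and $\omega$ is a product form. The preimage of $T$ in $E$ is a locally finite union of disjoint tori, the \emph{lifts} of $T$. For each of them the projection to $B$ induces an isomorphism on $\pi_1$. We call a union of tori of the form $B\times\{w\}$ \emph{flat}.

The next lemma is a standard application of Theorem~\ref{theorem:mcduff}; compare \cite{elp:unknot} and \cite{hi}.

\begin{lemma}\label{lemma:braiding}
Let $S\subset B\times\cc$ be a finite union of disjoint embedded symplectic tori. There is a compactly supported diffeomorphism $\Theta$ of $B\times\cc$ such that the projection $\Theta(S)\to B$ is a covering map and all the planes $\Theta^{-1}(\{z\}\times\cc)$ are symplectic.
\end{lemma}

\begin{proof}
Choose a tame $J$ that makes $S$ holomorphic and is a constant product structure outside a compact set. It extends to $B\times\cp^1$, where it is tamed by a product form. Each sphere given by Theorem~\ref{theorem:mcduff} meets $B\times\{\infty\}$ once, transversely, and this defines a fibration $p:B\times\cp^1\to B$ with $p(z,\infty)=z$. By positivity of intersections, $p$ restricts on each component of $S$ to a branched covering, branched at the tangencies with the fibers. By the Riemann-Hurwitz formula there are no branch points.

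Since $p$ is smooth along $B\times\{\infty\}$, the difference $p(z,w)-z$ and its first derivatives in the flat metric tend to zero as $w\to\infty$. We cut this difference off over a distant annulus. The result is still a fibration with symplectic fibers, and it is the projection for large $|w|$. The group of compactly supported diffeomorphisms of the plane is contractible \cite{smale}. Hence there is a trivialization $\Theta$ of $p$ that is the identity for large $|w|$.
\end{proof}

\begin{definition}\label{def:monodromy}
If $\Theta(S)\to B$ has degree $k$, then $\Theta(S)$ defines a map from $B$ to the space of $k$-point subsets of $\cc$. The induced homomorphism $\beta_S$ from $\Gamma=\pi_1(B)$ to the braid group on $k$ strands is the \emph{braid monodromy} of $S$.
\end{definition}

We have $\pi_1(E\setminus S)=F_k\rtimes\Gamma$, where $\Gamma$ is carried by a distant flat torus $B\times\{w_0\}$ and acts on the free group $F_k$ through $\beta_S$. Artin's action is faithful, so
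\begin{equation}\label{eq:criterion}
\beta_S\text{ is trivial}\quad\Longleftrightarrow\quad \pi_1(B\times\{w_0\})\text{ is central in }\pi_1(E\setminus S).
\end{equation}
Thus the triviality of $\beta_S$ does not depend on any choices, and it is preserved by compactly supported diffeomorphisms. Configuration spaces of $\cc$ are aspherical. Therefore, when $\beta_S$ is trivial, we may change $\Theta$ by a compactly supported fiberwise isotopy and arrange that $\Theta(S)$ is flat.

Suppose that $S_1$ and $S_2$ are disjoint symplectic tori of degree one over $B$. Then $H_1(E\setminus S_1)=\Gamma\oplus\zz\mu_1$, where $\Gamma$ is carried by $B\times\{w_0\}$ and $\mu_1$ is the meridian. The $\mu_1$-components of the loops on $S_2$ define a homomorphism
\[
\lk(S_1,S_2):\Gamma\to\zz .
\]
It records the linking numbers of the braids $\beta_{S_1\cup S_2}(\lambda)$. It is invariant under translations of $E$, and it vanishes when $S_1$ and $S_2$ project into disjoint disks in $\cc$.

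\begin{lemma}\label{lemma:ab}
In Theorem~$\ref{theorem:1}$, {\rm (a)} implies {\rm (b)}. If {\rm (b)} holds, then $\Gamma=\Lambda\cap A$, i.e. $[T]$ is primitive.
\end{lemma}

\begin{proof}
Suppose that the preimage of $T$ in $\rr^4/\Lambda'$ is isotopic to a union of affine tori. Let $S\subset E$ be a finite union of lifts. Lifting the isotopy, we see that the preimage of $S$ in $\rr^4/(\Gamma\cap\Lambda')$ is isotopic to a flat link. By (\ref{eq:criterion}), $\beta_S$ is trivial on the finite index subgroup $\Gamma\cap\Lambda'$. Braid groups are torsion-free, so $\beta_S$ is trivial.

Now assume (b). Lift $T$ to a torus in $\rr^4/(\Lambda\cap A)$ and apply Lemma~\ref{lemma:braiding} there. The monodromy of this torus is transitive on $[\Lambda\cap A:\Gamma]$ strands. It is trivial on $\Gamma$ by (b), and hence trivial. So there is only one strand.
\end{proof}

\section{Pseudoholomorphic Cylinders}\label{section:cylinders}

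Write $S^1=\rr/\zz$. Let $W$ be the quotient of $\rr^4$ by a discrete group of translations, and let $t\neq0$ be an element of that group. A \emph{cylinder of class $t$} is a map $u:\rr\times S^1\to W$ of the form
\[
u(s,\theta)=\theta t+y(s,\theta),\qquad y:\rr\times S^1\to\rr^4 .
\]
All norms are taken in a fixed flat metric. The following estimate is modeled on the bound of Conley and Zehnder \cite{cz} for bounded trajectories of the action functional on a torus. See \cite{bangert} for earlier work on entire curves in tame almost complex tori.

\begin{lemma}\label{lemma:estimate}
Let $\alpha$ be a $1$-form and $J$ an almost complex structure on $W$, both bounded together with all derivatives. Suppose that $(\omega+d\alpha)(\xi,J\xi)\geq\varepsilon|\xi|^2$ for some $\varepsilon>0$. Then there is a constant $C$, depending only on $\omega$, $t$, $\varepsilon$ and the bounds for $\alpha$ and $J$, such that every $J$-holomorphic cylinder $u$ of class $t$ with $\sup|du|<\infty$ satisfies
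\[
|du|\leq C .
\]
If $\alpha=0$, then $C$ can be chosen so that the linear function $h=\omega(\,\cdot\,,t)$ also satisfies
\begin{equation}\label{eq:height}
C^{-1}(s'-s)-C\;\leq\; h(y(s',\theta'))-h(y(s,\theta))\;\leq\; C(s'-s)+C\qquad (s'\geq s).
\end{equation}
\end{lemma}

\begin{proof}
All constants below are positive and depend only on the listed data. Define
\[
e(s)=\int_{S^1}|du|^2\,d\theta,\qquad
Q(s)=\int_{S^1}\Big(\tfrac12\,\omega(y,\partial_\theta y)+\alpha(\partial_\theta u)\Big)\,d\theta .
\]
Note that $e(s)\geq|t|^2$. The integral of $\omega(y,\partial_\theta y)$ does not change when a constant is added to $y$. Hence Wirtinger's inequality gives $|Q|\leq C_1e$. In particular $Q$ is a bounded function. Differentiating, we find
\begin{equation}\label{eq:Q}
Q'=\int_{S^1}(\omega+d\alpha)(\partial_su,\partial_\theta u)\,d\theta-\int_{S^1}\omega(\partial_su,t)\,d\theta .
\end{equation}
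The first integral is at least a positive multiple of $e$, and the second is bounded by a multiple of $\sqrt e$. Therefore
\[
Q'\;\geq\; c\,e-C_2\;\geq\; \frac{c}{C_1}\,|Q|-C_2 .
\]
So $Q'\geq1$ wherever $|Q|\geq R:=C_1(C_2+1)/c$. If $Q>R$ at some point, then $Q\to+\infty$ as $s\to+\infty$. If $Q<-R$ at some point, then $Q\to-\infty$ as $s\to-\infty$. Both are impossible, and so $|Q|\leq R$. It follows that
\[
\int_s^{s+1}e\;\leq\;(2R+C_2)/c\qquad\text{for all }s .
\]

Suppose that there were no uniform bound for $|du|$. Rescaling the domain and translating the target, we would obtain a nonconstant plane $v:\cc\to\rr^4$ of finite energy. It would be holomorphic for a limit $J_\infty$ that is tamed by $\omega+d\alpha_\infty$, with $\alpha_\infty$ bounded. Finite energy gives disks $D_j$ exhausting $\cc$ for which the lengths $\ell_j$ of $v(\partial D_j)$ tend to zero. By Stokes' theorem the integral of $v^*(\omega+d\alpha_\infty)$ over $D_j$ is $O(\ell_j^2+\ell_j)$. Thus $v$ is constant, a contradiction.

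The upper bound in (\ref{eq:height}) follows from the bound on $du$. If $\alpha=0$, then (\ref{eq:Q}) shows that the derivative of $Q+\int_{S^1} h(y)\,d\theta$ is at least a positive multiple of $e\geq|t|^2$. Since $|Q|\leq R$ and the loops $u(s,\cdot)$ have bounded length, the lower bound follows.
\end{proof}

Let $T'\subset T^4$ be a $C^1$-small push-off of $T$, so that $T'$ is symplectic. We choose its framing so that a lift of $T$ and the adjacent lift of $T'$ have $\lk=0$. This condition does not depend on the lift.

Fix a primitive element $t\in\Gamma$. Choose linear coordinates $(x,\theta)$ on $A$ with $t=\partial_\theta$ and $\omega|_A=dx\wedge d\theta$, and consider the infinite cyclic cover
\[
\hat E\,:=\,\rr^4/\zz t\,=\,Z\times\cc\;\longrightarrow\; E,\qquad Z=\rr\times S^1 .
\]
The point of the next lemma is that the constant $C_0$ is independent of $S$.

\begin{lemma}\label{lemma:circle}
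There is a constant $C_0$ with the following property. Let $S\subset E$ be a finite union of lifts of $T$ and $T'$ with trivial braid monodromy, and let $K\subset\hat E$ be compact. Then there is a continuous circle action on $\hat E$ that preserves the preimage of each component of $S$, whose orbits represent $t$, and whose orbits through $K$ have length at most $C_0$.
\end{lemma}

\begin{proof}
Let $J_0$ be the constant product structure with $J_0\partial_x=\partial_\theta$. Choose an $\omega$-tame structure $J$ on $T^4$ that makes $T\cup T'$ holomorphic, and a path of tame structures from $J$ to $J_0$. For $R\geq1$, let $J^R$ be the structure on $E$ that equals $J$ for $|w|\leq R$, runs through this path for $R\leq|w|\leq R+1$, and equals $J_0$ for $|w|\geq R+1$. The lifts of these structures to $\hat E$ satisfy the hypotheses of Lemma~\ref{lemma:estimate} with $\alpha=0$, uniformly in $R$. Let $C$ be the resulting constant, and put $C_0=C+1$.

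Given $S$, fix $R$ with $S\subset\{|w|<R\}$. Take $\Theta$ as in Lemma~\ref{lemma:braiding} with
\[
\Theta(S)=B\times\{w_1,\dots,w_k\}.
\]
The form $\Theta_*\omega$ is positive on these flat tori and on the planes $\{z\}\times\cc$. The compactly supported closed form $\Theta_*\omega-\omega$ has integral zero over such a plane, because $\pi_2(E)=0$. Hence $\Theta_*\omega=\omega+d\alpha$ with $\alpha$ compactly supported on $E$. We lift $\alpha$, $\Theta$ and $J^R$ to $\hat E$ without changing notation.

We now make everything standard for large $|x|$, using Thurston's construction of symplectic forms on fibrations. Let $\chi:\rr\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and equal to $0$ on $[1,\infty)$. Let $\kappa\geq0$ be a smooth function supported in $(-1,2)$. Let $N$ range over the large positive $x$-coordinates of elements of $\Gamma$, and set
\[
\omega_N\,=\,\omega+d\big(\chi(|x|-N)\,\alpha\big)+\kappa(|x|-N)\,dx\wedge d\theta .
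\]
On each plane $\{z\}\times\cc$ this is a convex combination of $\omega$ and $\Theta_*\omega$, and so it is positive. The last term therefore increases $\omega_N\wedge\omega_N$. If $\kappa$ is large enough on $[0,1]$, then $\omega_N$ is symplectic and is positive on the cylinders $Z\times\{w_i\}$, for all $N$. Choose an $\omega_N$-tame structure $J_N$ such that
\begin{itemize}
\item $J_N=\Theta_*J^R$ for $|x|\leq N-1$,
\item $J_N=J_0$ for $|x|\geq N+2$, and also for large $|w|$,
\item the cylinders $Z\times\{w_i\}$ are $J_N$-holomorphic.
\end{itemize}
We make these choices so that, on each of the two transition regions, the structures for different $N$ are translates of one another by elements of $\Gamma$. Note that $\omega_N=\omega+d\alpha_N$, where
\[
\alpha_N=\chi(|x|-N)\,\alpha+\Big(\int_0^x\kappa(|r|-N)\,dr\Big)\,d\theta .
\]
The pairs $(\alpha_N,J_N)$ satisfy the hypotheses of Lemma~\ref{lemma:estimate} with bounds that depend on $S$ but not on $N$.

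Compactify $Z$ to $\cp^1$, and replace $\cc$ by a large square with opposite sides identified. Then $J_N$ extends to $\cp^1\times T^2$. It is tamed by the form obtained from $\omega_N$ by making the two ends of $Z$ have finite area. Apply Theorem~\ref{theorem:mcduff}. The spheres $\cp^1\times\{w\}$, where $w$ is one of the $w_i$ or lies near the boundary of the square, are fibers. Every fiber meets each of the two tori at infinity once, transversely. Removing these tori and adding the cylinders $Z\times\{w\}$ outside the square, we obtain a foliation of $\hat E$ by $J_N$-holomorphic cylinders of class $t$. Each of them has bounded derivative, because it extends holomorphically and transversely across the tori at infinity.

A leaf has a conformal parametrization by $\rr\times S^1$ that is unique up to translation. Rotating all leaves thus defines a continuous circle action, which preserves each $Z\times\{w_i\}$. Its conjugate by $\Theta^{-1}$ preserves the preimage of each component of $S$. We claim that for large $N$ the orbits of the conjugated action through $K$ have length at most $C_0$.

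If not, there are parametrized leaves $u_N$, with $N\to\infty$ and $u_N(0,0)\in\Theta(K)$, such that the loops $\Theta^{-1}u_N(0,\cdot)$ are longer than $C_0$. By Lemma~\ref{lemma:estimate}, $|du_N|$ is bounded independently of $N$. So a subsequence converges in $C^\infty_{\rm loc}$ to a $\Theta_*J^R$-holomorphic cylinder $u$ with bounded derivative. Then $\Theta^{-1}\circ u$ is a $J^R$-holomorphic cylinder of class $t$ with bounded derivative. A second application of Lemma~\ref{lemma:estimate} shows that its derivative is at most $C$. Thus the loop $\Theta^{-1}u(0,\cdot)$ has length at most $C=C_0-1$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma:bc}
If\/ {\rm (b)} holds, then $\pi_1(T')$ is central in $\pi_1(T^4\setminus T)$. In particular {\rm (b)} implies {\rm (c)}.
\end{lemma}

\begin{proof}
First note that a finite union $S_0$ of lifts of $T$ still has trivial monodromy after we add the adjacent lifts of $T'$. Indeed, choose $\Theta$ with $\Theta(S_0)$ flat. The push-offs have $\lk=0$, so their images are isotopic to flat push-offs, and (\ref{eq:criterion}) applies.

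Let $t\in\Gamma=\pi_1(T')$ be primitive, and let $\gamma$ be a loop in $T^4\setminus T$ based at a point of $T'$. Lift it to a path $\hat\gamma$ in $\hat E$. Choose a finite union $S\subset E$ of lifts of $T$, together with the adjacent lifts of $T'$, that is large enough in the following sense. Its preimage in $\hat E$ contains the endpoints of $\hat\gamma$, and it contains every component of the preimage of $T$ that comes within distance $C_0$ of $\hat\gamma$.

Apply Lemma~\ref{lemma:circle} with $K$ the image of $\hat\gamma$, and let the circle action sweep out an annulus from $\hat\gamma$. The annulus misses the components of the preimage of $T$ that lie over $S$, since they are invariant and disjoint from $\hat\gamma$. It misses the other components, since they are too far away. Its two boundary circles lie in the preimage of $T'$ and represent $t$. Projecting to $T^4\setminus T$, we conclude that $\gamma$ commutes with $t$. Primitive elements generate $\Gamma$, and the lemma follows.
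\end{proof}

\section{Construction of the Isotopy}\label{section:isotopy}

Throughout this section we assume (c). Both (a) and (c) are topological conditions, so we may perturb $\omega$ to a rational constant form for which $T$ is still symplectic. Then $A^\omega$ is spanned by two vectors $v_1,v_2\in\Lambda$. After changing the sign of $v_2$ and rescaling $\omega$, we may assume that $h=\omega(\,\cdot\,,v_1)$ satisfies $h(v_2)=1$. Put
\[
M\,:=\,\rr^4/(\Gamma\oplus\zz v_1)\,=\,B\times S^1\times\rr ,
\]
where the last coordinate is $h$. Let $\tau:M\to M$ be translation by $v_2$, and let $\LL\subset M$ be the preimage of $T$. It is a $\tau$-invariant union of tori of degree one over $B$, and they fall into finitely many $\tau$-orbits. So $h$ varies by at most a constant $D$ on each of them. Our goal is to find a standard $3$-torus in $M$ that is disjoint from all of $\LL$.

Choose a tame $J$ on $T^4$ that makes $T$ holomorphic. Let $J_0$ be a constant product structure on $M$ with $J_0v_2=v_1$. For an integer $N>0$, let $J_N$ now denote a tame structure on $M$ that equals $J$ for $|h|\leq N$ and $J_0$ for $|h|\geq N+1$, where the interpolations are translates of two fixed ones. Let $\LL_N$ be the union of the components of $\LL$ contained in $\{|h|\leq N\}$.

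Compactify $M$ to $B\times\cp^1$ and apply Theorem~\ref{theorem:mcduff}. As before, we obtain a fibration $M\to B$ by $J_N$-holomorphic cylinders $\Sigma_z$, $z\in B$, of class $v_1$. Each component of $\LL_N$ is a section. The conclusions of Lemma~\ref{lemma:estimate}, including (\ref{eq:height}), hold for these cylinders uniformly in $z$ and $N$. We take $N$ large and give the punctured cylinder
\[
\Sigma_z^\circ\,:=\,\Sigma_z\setminus\LL_N
\]
its complete conformal hyperbolic metric.

\begin{lemma}\label{lemma:finite}
The bundle $M\setminus\LL_N\to B$ is trivial. Moreover every finite union of components of $\LL$ is isotopic in $M$ to a union of tori of the form $B\times\{{\rm pt}\}$.
\end{lemma}

\begin{proof}
The central subgroup in (c) lies in $\pi_1(M\setminus\LL)$, which surjects onto $\pi_1(M\setminus\LL_N)$. So the latter group has a central subgroup that maps isomorphically onto $\pi_1(B)$. Hence the monodromy acts trivially on $\pi_1(\Sigma_z^\circ)$ up to conjugation. It is therefore trivial in the mapping class group, and a bundle of hyperbolic surfaces with trivial monodromy is trivial \cite{fm}.

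Join $J_N$ to $J_0$ through tame structures that are standard for $|h|\geq N+1$. Theorem~\ref{theorem:mcduff} and Ehresmann's theorem give an isotopy of $M$ that takes our fibration to the product fibration. It takes $\LL_N$ to the graph of a map from $B$ to a configuration space of $S^1\times\rr$, which is aspherical. A pure braid in the cylinder that is trivial as a mapping class is a power of the full rotation. The power is zero here, since each component of $\LL_N$ has fundamental group $\Gamma\subset\pi_1(M)$. So the map is null-homotopic. This proves the second statement, as $N$ is arbitrary.
\end{proof}

\begin{lemma}\label{lemma:geodesic}
There is a constant $C_1$, independent of $N$ and $z$, such that whenever $|r|\leq N-C_1$, the surface $\Sigma_z^\circ$ contains a simple closed geodesic $\gamma_{z,r}$ that separates the two ends of $\Sigma_z$ and lies in $\{|h-r|\leq C_1\}$.
\end{lemma}

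\begin{proof}
In this proof, ``bounded'' means bounded independently of $N$, $z$ and $r$. Identify $\Sigma_z$ conformally with $\rr\times S^1$ so that $h=r$ at $(0,0)$. By (\ref{eq:height}), the band $|s|\leq2$ can meet only a bounded number of components of $\LL$, and so it contains a bounded number of punctures. Hence some circle $\{s=s_0\}$ with $|s_0|\leq1$ stays a definite distance away from all punctures. By the Schwarz lemma its hyperbolic length is bounded.

By (\ref{eq:height}) and the periodicity of $\LL$, if $N-|r|$ is large enough there are punctures $q_-$ below this circle and $q_+$ above it, with $|s(q_\pm)|$ bounded. In particular the circle is not peripheral. Let $\gamma_{z,r}$ be the simple closed geodesic isotopic to it. It has bounded length. It separates $q_-$ and the lower end from $q_+$ and the upper end, and so it contains a point with $s(q_-)\leq s\leq s(q_+)$.

By the Schwarz lemma again, $\gamma_{z,r}$ has bounded length in the hyperbolic metric of $(\rr\times S^1)\setminus\{q_+\}$. Up to translation this is one fixed complete metric. Thus $|s|$ is bounded along $\gamma_{z,r}$, and by (\ref{eq:height}) so is $|h-r|$.
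\end{proof}

\begin{lemma}\label{lemma:wall}
There is an embedded $3$-torus $H\subset M\setminus\LL$ that is isotopic in $M$ to $\{h=0\}$.
\end{lemma}

\begin{proof}
Let $t,a$ be a basis of $\Gamma$, which we also regard as central elements of $\pi_1(M\setminus\LL)$. Increase $C_1$ slightly so that the boundary of $K=\{|h|\leq C_1\}$ is transverse to $\LL$. Then $K\setminus\LL$ is connected and its fundamental group is finitely generated. So there is a larger compact slab $K'$ such that $t$ and $a$ are represented by loops in $K'\setminus\LL$ which commute, in $\pi_1(K'\setminus\LL)$, with the image of $\pi_1(K\setminus\LL)$. Choose an integer $k>2C_1+D+1$ for which $\tau^{\pm k}K'$ are disjoint from $K'$. None of these choices depends on $N$. Now take $N$ much larger than $k$.

Fix $z_0\in B$ and put $\delta=\gamma_{z_0,0}$. By Lemma~\ref{lemma:finite} we may write $M\setminus\LL_N=B\times\Sigma^\circ$. The isotopy class of $\delta$ then determines a simple closed geodesic $\delta_z$ in every fiber $\Sigma_z^\circ$. It depends smoothly on $z$, and so
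\[
H\,=\,\bigcup_{z\in B}\delta_z
\]
is a smooth hypersurface disjoint from $\LL_N$. The fibration of $M$ is isotopic to the product fibration, and the space of essential simple closed curves in a cylinder is contractible. Hence $H$ is isotopic to $\{h=0\}$. It remains to show that $H$ misses the rest of $\LL$.

We claim that $\delta_z$ does not cross $\gamma:=\gamma_{z,\pm k}$. Since $N$ is large, $\delta$ lies in $K\setminus\LL$ and $\gamma$ lies in $\tau^{\pm k}K\setminus\LL$. By the choice of $K'$, the commuting pairs $(t,\delta)$ and $(a,\gamma)$ are realized by maps of tori into $K'\setminus\LL$ and $\tau^{\pm k}K'\setminus\LL$, respectively. These two maps have disjoint images. In the aspherical manifold $B\times\Sigma^\circ$ they are homotopic to the product tori $t\times\delta$ and $a\times\gamma$, because the center of $\pi_1(B\times\Sigma^\circ)$ is $\pi_1(B)$.

Suppose that the geodesics $\delta_z$ and $\gamma$ cross. Based at a crossing point, high powers of them generate the fundamental group of a hyperbolic one-holed torus. By Scott's theorem \cite{scott}, this one-holed torus embeds in a finite cover $\Sigma'$ of $\Sigma^\circ$. Thus $\Sigma'$ contains closed curves $\delta'$ and $\gamma'$ that cover $\delta_z$ and $\gamma$ and have algebraic intersection number $\pm1$. Then $t\times\delta'$ and $a\times\gamma'$ have intersection number $\pm1$ in $B\times\Sigma'$. But they are homotopic to disjoint tori. This contradiction proves the claim.

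Some component of $\LL_N$ lies in $\{C_1<h<k-C_1\}$. After enlarging $k$ at the outset if necessary, (\ref{eq:height}) ensures that we can choose this component so that its puncture lies above $\delta$ in $\Sigma_{z_0}$ and below $\gamma_{z,k}$ in every $\Sigma_z$. By continuity the puncture lies above $\delta_z$ for every $z$. So $\delta_z$ lies below $\gamma_{z,k}$, and in the same way it lies above $\gamma_{z,-k}$. By (\ref{eq:height}), $|h|$ is bounded on $H$ independently of $N$. The components of $\LL$ that are not in $\LL_N$ lie in $\{|h|\geq N-D\}$, and so they miss $H$ when $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{theorem:1}$]
By Lemmas~\ref{lemma:ab} and \ref{lemma:bc}, it remains to deduce (a) from (c). Choose a compactly supported isotopy of $M$ that takes $H$ to $\{h=0\}$, and an integer $m$ such that its support lies in $\{|h|<m/2\}$. Perform this isotopy and all of its $\tau^m$-translates at once. The link $\LL$ is carried to a $\tau^m$-invariant link $\LL'$ that misses $\{h\in m\zz\}$.

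The part of $\LL'$ in the slab $\{0<h<m\}$ is isotopic to a finite sublink of $\LL$. By Lemma~\ref{lemma:finite} it is isotopic in $M$ to a union of tori $B\times\{{\rm pt}\}$, which we may place in the same slab. Compose this isotopy with a diffeomorphism $\rr\to(0,m)$ in the coordinate $h$ that is the identity on an interval containing the heights of the initial and final links. We get an isotopy inside the slab.

Both isotopies descend to
\begin{equation}\label{eq:cover}
M/\langle\tau^m\rangle\,=\,\rr^4/(\Gamma\oplus\zz v_1\oplus\zz mv_2)\,=\,B\times T^2 ,
\end{equation}
which is a finite cover of $T^4$. Together they take the preimage of $T$ to a union of parallel affine tori.
\end{proof}

\begin{corollary}\label{cor:complement}
If $T$ satisfies the conditions of Theorem~$\ref{theorem:1}$, then $[T]$ is primitive and $T^4\setminus T$ is homotopy equivalent to $T^2\times(T^2\setminus\{{\rm pt}\})$.
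\end{corollary}

\begin{proof}
Primitivity is part of Lemma~\ref{lemma:ab}. Let $d$ be the degree of the cover (\ref{eq:cover}). Its lattice contains $\Gamma$, so $T$ has $d$ lifts, and their complement is diffeomorphic to $B\times(T^2\setminus\{d\text{ points}\})$. Hence $T^4\setminus T$ is aspherical, and the kernel of $\pi:=\pi_1(T^4\setminus T)\to\Lambda$ is free.

Regard $\Gamma$ as a central subgroup of $\pi$. The group $\pi/\Gamma$ is an extension of $\Lambda/\Gamma\cong\zz^2$ by a free group, and so it is torsion-free. It contains the free group $\pi_1(T^2\setminus\{d\text{ points}\})$ with index $d$. By Stallings' theorem \cite{stallings} it is free, and its Euler characteristic is $-1$. The central extension therefore splits, and $\pi\cong\zz^2\times F_2$.
\end{proof}

\section{Application to Lagrangian Tori}\label{section:lagrangian}

Let $L\subset(T^4,\omega)$ be an embedded Lagrangian torus with $[L]\neq0$. Choose a constant $2$-form $\eta_0$ with $\int_L\eta_0>0$, and a cohomologous closed form $\eta$ that restricts to an area form on $L$. For small $\varepsilon>0$ the torus $L$ is symplectic for $\omega+\varepsilon\eta$, as in \cite{gompf}. By Moser's theorem, $L$ is smoothly isotopic to a torus that is symplectic for the constant form $\omega+\varepsilon\eta_0$. So the braid monodromy and the linking homomorphisms of Section~\ref{section:braid} are defined for the lifts of $L$ to $E=\rr^4/\Gamma$, and Theorem~\ref{theorem:1} applies to $L$.

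Recall that for $\lambda\in\pi_1(L)$, Luttinger surgery removes a neighborhood of $L$ and glues in $T^2\times D^2$ so that $\mu\lambda$ bounds a disk. Here $\mu$ is the meridian and $\lambda$ is pushed off by the Lagrangian framing. The result is symplectic, and the form is unchanged away from $L$ \cite{luttinger,adk}. The idea of using this surgery to restrict the topology of Lagrangian tori is due to Luttinger \cite{luttinger} and to Eliashberg and Polterovich \cite{elp:luttinger}.

\begin{lemma}\label{lemma:abelian}
Any manifold obtained from $(E,\omega)$ by Luttinger surgeries along finitely many lifts of $L$ has fundamental group $\zz^2$.
\end{lemma}

\begin{proof}
Since $\int_L\omega=0$, the plane spanned by $\Gamma$ is Lagrangian, and $(E,\omega)\cong T^*T^2$. The surgeries take place inside a large disk bundle, and they turn it into a strong symplectic filling of the standard contact $3$-torus. Wendl \cite{wendl} proved that every such filling is diffeomorphic to a blow-up of $T^2\times D^2$.
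\end{proof}

\begin{lemma}\label{lemma:linking}
Any two distinct lifts $L_1$ and $L_2$ of $L$ have $\lk(L_1,L_2)=0$. The same holds for a lift and its Lagrangian push-off.
\end{lemma}

\begin{proof}
Let $\ell:\Gamma\to\zz$ be the linking homomorphism of a lift with its Lagrangian push-off. It is the same for all lifts, since they are translates of one another. Put $f=\ell-\lk(L_1,L_2)$. The monodromy of $L_1\cup L_2$ consists of full twists. Undoing them by rotating the fibers, we identify $E\setminus(L_1\cup L_2)$ with the product of $B$ and a twice-punctured plane. Its fundamental group is the product of $\Gamma$ and the free group on $\mu_1$ and $\mu_2$, and the Lagrangian push-off of $\lambda$ from $L_i$ is $\lambda\mu_i^{f(\lambda)}$.

Perform Luttinger surgery on both tori along $n\lambda$. The new fundamental group surjects onto the free product of two copies of $\zz/(1+nf(\lambda))$. If $f(\lambda)\neq0$ and $n$ is large, this contradicts Lemma~\ref{lemma:abelian}. Hence $\lk(L_1,L_2)=\ell$ for every pair of distinct lifts. Taking two lifts that are far apart, we find $\ell=0$.
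\end{proof}

\begin{lemma}\label{lemma:trivial}
Every finite union $S$ of lifts of $L$ has trivial braid monodromy.
\end{lemma}

\begin{proof}
We use the Nielsen-Thurston classification \cite{fm}. Suppose first that one of the pure braids $\beta_S(\lambda)$ has a pseudo-Anosov component. This component is a disk with holes and punctures. Keep the strands at its punctures and one strand from each hole, and discard all other components of $S$. We may then assume that $S$ has $k\geq3$ components and that $\beta_S(\lambda)$ is pseudo-Anosov.

The pure mapping class group of the $k$-punctured plane is torsion-free, so the centralizer of a pseudo-Anosov element in it is infinite cyclic. Hence $\Gamma$ has a basis $t,a$ such that $\beta_S(t)$ is trivial as a mapping class and $\beta_S(a)$ is pseudo-Anosov. It follows that
\[
E\setminus S\;\cong\; S^1\times Y ,
\]
where $Y$ is the mapping torus of $\beta_S(a)$. By Thurston's theorem \cite{thurston}, $Y$ is a hyperbolic $3$-manifold with $k+1$ cusps.

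Perform Luttinger surgery along $na$ on every component of $S$. After we kill the central $S^1$ factor, the new fundamental group becomes that of the Dehn filling of $k$ cusps of $Y$ along slopes $\mu_i+nl_i$. Here the $l_i$ are longitudes that do not depend on $n$. For large $n$ this filling is hyperbolic, by the hyperbolic Dehn surgery theorem \cite{thurston}. Its fundamental group is then nonabelian, which contradicts Lemma~\ref{lemma:abelian}.

So, for any $S$ and $\lambda$, some power of $\beta_S(\lambda)$ is a product of nonzero powers of Dehn twists along disjoint, non-isotopic curves, each enclosing at least two strands. Suppose that there is at least one curve, and take an outermost one. It encloses two strands that are not both enclosed by any smaller curve of the family. Their linking number is the exponent of the twist, up to sign, which contradicts Lemma~\ref{lemma:linking}. Thus a power of $\beta_S(\lambda)$ is trivial, and hence so is $\beta_S(\lambda)$.
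\end{proof}

Theorem~\ref{theorem:2} now follows from Lemma~\ref{lemma:trivial}, Theorem~\ref{theorem:1} and Corollary~\ref{cor:complement}.

\begin{proof}[Proof of Corollary~$\ref{cor:luttinger}$]
By Lemmas~\ref{lemma:linking} and \ref{lemma:bc}, the Lagrangian push-off of $L$ carries a central subgroup $\Gamma$ of $\pi_1(T^4\setminus L)$. The cover (\ref{eq:cover}) is trivial over a neighborhood of $L$, so it induces a finite cover $\tilde X\to X$. The manifold $\tilde X$ is obtained from $B\times(T^2\setminus\{d\text{ disks}\})$ by filling each boundary component along a slope $\mu\lambda$. Since $\lambda$ is central, it lies in $\pi_1(B)$. Each filling therefore extends the principal $B$-bundle over a disk, and $\tilde X$ is a principal $T^2$-bundle over $T^2$.

In particular $X$ is aspherical, and $\Gamma$ injects into $\pi_1(X)$. Its image is central, with quotient $\Lambda/\Gamma\cong\zz^2$. So $X$ is homotopy equivalent to a principal $T^2$-bundle over $T^2$. A homotopy equivalence between closed aspherical $4$-manifolds with polycyclic fundamental group is homotopic to a homeomorphism \cite[Theorem~11.5]{fq}.
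\end{proof}

\begin{remark}
The tori $S^1\times\hat B_{p,q}$ of \cite{ep} can be placed in a neighborhood of an affine symplectic torus in $T^4$. Their lifts have nontrivial braid monodromy, and so they remain knotted in every finite cover. Thus condition (b) cannot be dropped for symplectic tori. It is natural to ask whether every symplectic torus in $T^4$ becomes a multisection of a torus fibration in some finite cover. Theorem~\ref{theorem:1} settles only the case of trivial monodromy, which we used in Lemma~\ref{lemma:circle} to complete the lifts to disjoint spheres.
\end{remark}

\begin{remark}
The large cover is needed because the hypersurface $H$ of Lemma~\ref{lemma:wall} may intersect its translate $\tau H$, and we do not know how to avoid this. Finite covers can erase smooth phenomena in $T^4$: Lou and Zhang \cite{lz} found non-isotopic symplectic forms on $T^4$ that become isotopic in a double cover. By Theorem~\ref{theorem:2}, any smooth knotting of a homologically nontrivial Lagrangian torus in $T^4$ would have to be of this unstable kind, and it would not be visible in the homotopy type of the complement.
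\end{remark}

\end{document}
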